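\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ww}{{\mathcal W}}
\newcommand{\dd}{{\mathcal D}}
\newcommand{\ff}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\KL}{{\rm K}}
\newcommand{\ii}{{\bf i}}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{deff}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Closed orbits in short intervals]{A density theorem for Ruelle transfer operators and closed orbits in short intervals}
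\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a basic set of a three-dimensional contact flow with an arbitrary H\"older weight. Let $\chi$ be the least Lyapunov exponent and $\alpha$ the least local dimension of the Gibbs measure along unstable leaves. We prove that the resonances of the Ruelle operator of height at most $T$, whose real parts are within $\eta$ of the pressure, lie in ${\mathcal O}(T^{64\eta/(\alpha\chi)+\ep})$ unit discs. We also prove that the Hannay--Ozorio de Almeida sum formula and the weighted prime orbit theorem hold in every interval $[t,t+\delta]$ with $e^{-\alpha\chi t/40}\le\delta\le1$. The constants $64$ and $40$ are absolute, so the admissible intervals do not depend on the spectral gap. In particular, the gaps between periods are eventually at most $e^{-ht/40}$, where $h$ is the topological entropy. The proofs rest on a mean value theorem for sums of products of singular measures, obtained by an entropy argument.
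\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a three-dimensional $C^\infty$ manifold with a contact form $\vartheta$, and let $\phi_t$ be its Reeb flow. Let $\Lambda$ be a {\it basic set}, that is, a compact, locally maximal, transitive hyperbolic set. We assume that $\Lambda$ is not a single closed orbit. The geodesic flows of closed and of convex cocompact negatively curved surfaces are of this type, and so are planar open billiards with the no-eclipse condition (see \cite{DSW}).

For a primitive closed orbit $\gamma\subset\Lambda$ we write $\lambda(\gamma)$ for its period, $\lambda_F(\gamma)$ for the integral of a function $F$ over $\gamma$, and $\lambda^u(\gamma)$ for the logarithm of the modulus of its unstable multiplier. Fix a H\"older function $F:\Lambda\to\R$, with pressure $P$ and equilibrium state $\mu_F$, and set
\begin{equation}\label{eq:ac}
\chi=\inf_\gamma\frac{\lambda^u(\gamma)}{\lambda(\gamma)}>0,\qquad
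\alpha=\inf_\gamma\frac{P\lambda(\gamma)-\lambda_F(\gamma)}{\lambda^u(\gamma)}\in(0,1].
\end{equation}

A Markov family reduces the flow to a one-sided shift $\sigma$ with a roof function $\tau$, and $F$ to a function $f$ on the shift space. Choose $\theta\in(0,1]$ with $f\in C^\theta$. Here $C^\theta$ consists of the functions whose oscillation on a cylinder is at most a constant times the $\theta$-th power of its diameter in the unstable leaf. The {\it Ruelle operator} is
$$L_{f-s\tau}\varphi(y)=\sum_{\sigma y'=y}e^{f(y')-s\tau(y')}\varphi(y'),\qquad\varphi\in C^\theta .$$
We call $s$ a {\it resonance} if $1$ is an eigenvalue of $L_{f-s\tau}$. Near the line $\Re s=P$ the resonances are the poles of $\zeta_F(s)=\prod_\gamma(1-e^{\lambda_F(\gamma)-s\lambda(\gamma)})^{-1}$ (see \cite{PP}).

Dolgopyat's method \cite{D} shows that $s=P$ is the only resonance in some strip $P-\eta_0<\Re s\le P$. It has been extended to many other flows (see \cite{St1}, \cite{N1}, \cite{St2}, \cite{TZ}, \cite{St3}). Pollicott and Sharp \cite{PoS1}, \cite{PoS2} used it to count closed geodesics, and Petkov and Stoyanov \cite{PS} treated general weights on basic sets by means of operators with two complex parameters. These arguments give, for H\"older $G$,
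\begin{equation}\label{eq:HO}
\lim_{t\to\infty}\ \frac1\delta\sum_{t<\lambda(\gamma)\le t+\delta}\lambda_G(\gamma)\,e^{\lambda_F(\gamma)-P\lambda(\gamma)}=\int G\,d\mu_F,
\qquad e^{-\kappa t}\le\delta\le1,
\end{equation}
with {\it some} $\kappa>0$. This is the sum formula of Hannay and Ozorio de Almeida \cite{HO} for a general weight. The exponent $\kappa$ is derived from the width $\eta_0$ of the strip, about which little is known in general. \\

{\bf Example 1.} Let $F=0$. Then $P$ is the topological entropy $h$, and $\alpha\chi=h\chi/\chi_{\max}$, where $\chi_{\max}=\sup_\gamma\lambda^u(\gamma)/\lambda(\gamma)$. On a closed hyperbolic surface $\alpha=\chi=1$, and the Selberg trace formula gives \eqref{eq:HO} with $G=1$ for every $\kappa<1/4$ (see \cite{Ran}). \\

{\bf Example 2.} Let the flow be Anosov and $\lambda_F=-\lambda^u$. Then $P=0$, $\alpha=1$ and $\mu_F$ is the volume. Here a strip of explicit width containing finitely many resonances is known \cite{T}, \cite{FT}. These results use the $L^2$ structure given by the volume, and they give no such strip for a general Gibbs measure of small dimension. \\

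{\bf Example 3.} On a convex cocompact hyperbolic surface with $F=0$ we have $\chi=1$, and $\alpha=h$ is the dimension of the limit set. The strip was obtained by Naud \cite{N1}. Bourgain and Dyatlov \cite{BD} showed that at high frequency its width is bounded below in terms of $h$ alone, by a small constant coming from the sum-product theorem. Jakobson and Naud \cite{JN} conjectured the width $h/2$. The density estimates of \cite{N2} and \cite{Dy} improve the fractal Weyl bound near $\Re s=h$, but they allow a resonance in every interval of heights of length one. \\

{\bf Example 4.} The Fourier transform between two discrete Cantor sets is a model for $L_{f-s\tau}$ at high frequency. Dyatlov and Jin \cite{DJ1} showed that for sets of a given dimension the gain over the trivial bounds can be arbitrarily small. So a lower bound for $\eta_0$ in terms of $\alpha$ and $\chi$ is not to be expected for general flows. \\

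In this paper we show that $\kappa$ can be chosen {\bf independently of the spectral gap}, as an absolute constant times $\alpha\chi$. The reason is the same as in Hoheisel's theorem on primes in short intervals \cite{Ho}: resonances may come close to the line $\Re s=P$, but they do so rarely.

\begin{thm}\label{t:density}
Let $0<\eta<\theta\alpha\chi/32$ and $\ep>0$. Then for $T\ge2$ the resonances with $\Re s\ge P-\eta$ and $|\Im s|\le T$ can be covered by
${\mathcal O}\big(T^{64\eta/(\alpha\chi)+\ep}\big)$ discs of radius one.
\end{thm}

Thus, if also $\eta<\alpha\chi/64$, almost all the boxes $[P-\eta,P]+\ii[n,n+1]$ are free of resonances. The estimates behind Theorem \ref{t:density} have two applications. The first is to the sum formula.

\begin{thm}\label{t:HO}
For all H\"older functions $F,G:\Lambda\to\R$ the formula \eqref{eq:HO} holds with $\kappa=\alpha\chi/40$, uniformly in $\delta$.
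\end{thm}

The second is to the counting function $\pi_F(t)=\sum_{\lambda(\gamma)\le t}e^{\lambda_F(\gamma)}$.

\begin{thm}\label{t:count}
{\rm (a)} Uniformly for $e^{-\alpha\chi t/40}\le\delta\le1$ we have
$$\pi_F(t+\delta)-\pi_F(t)\sim\frac1t\int_t^{t+\delta}e^{Ps}\,ds,\qquad t\to\infty .$$
{\rm (b)} For all large $t$ the interval $[t,\,t+e^{-ht/40}]$ contains the period of a primitive closed orbit.
\end{thm}

There is no pinching or pressure condition in these statements. Since there are at most $e^{ht}$ periods up to $t$ for large $t$, the number $1/40$ in (b) cannot be replaced by one greater than $1$. The same holds in (a) and in Theorem \ref{t:HO}, already for the surfaces of Example 3. So the exponents are optimal up to an absolute factor. We have not tried to optimize this factor, and in Examples 1 and 2 the special methods quoted above give more. We do not prove that the strip in Theorem \ref{t:density} contains only finitely many resonances.

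The main step is Theorem \ref{t:mean} in Sect. 3. In its simplest case it says that a sum of $k\ge6/\alpha$ independent products $a_ix_i$ has full $L^2$ dimension, provided the factors have dimension at least $\alpha$ at every point and scale. For an individual self-similar measure with exponential separation, results of this kind are due to Hochman \cite{H} and Shmerkin \cite{Sh}. Here there is no self-similarity, and the exponentially rare configurations in which the terms resonate have to be controlled. Positive definiteness lets us exclude resonance among the leading digits of one factor. These digits carry bounded information, so they are almost independent of most digits of the other factor. This reduces the $L^2$ estimate to a statement about the entropy of typical projections, proved in Sect. 2.

Several ideas are borrowed. The decomposition into scales is the method of local entropy averages of Hochman and Shmerkin \cite{HS}. The principle that approximate invariance under translations forces uniformity comes from \cite{H}. The use of the finer digits of a direction to produce such translations follows the projection theorems of Orponen \cite{O} and Wu \cite{W}, which are the closest results to Theorem \ref{t:proj}. Lemma \ref{l:decay} is a version of the argument of \cite{D} and \cite{DJ2}. None of these results is used as a black box. The dynamical part of the paper occupies Sects. 4--7.

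\section{Projections in diffuse directions}

The flow does not appear in this section or the next. In both, logarithms are to the base $2$, and $H$ and $I$ denote Shannon entropy and mutual information. All probability spaces are standard.

\begin{deff}
A {\rm tree} with constants $\alpha\in(0,1]$ and $C_0$ is a probability space $(\Omega,\mu)$ with a real random variable $x$, $|x|\le C_0$, and a refining sequence of finite partitions into sets of positive measure, the $0$-th partition being trivial. The elements of the $j$-th partition are called atoms of depth $j$. We require that every atom $A$ of depth $j$ contain at most $C_0$ atoms of depth $j+1$, and that for every interval $J$
\begin{equation}\label{eq:tree}
\diam x(A)\le C_02^{-j},\qquad \mu(x\in J\mid A)\le C_0(2^j|J|)^\alpha .
\end{equation}
\end{deff}

If $A$ has depth $j$ and $\bar x\in x(A)$, then $A$ with the variable $2^j(x-\bar x)$ is a tree with the same constants. If $\Phi$ is bi-Lipschitz, then $\Omega\times\Omega$ with the variable $\Phi(x)-\Phi(x')$ is a tree with the same $\alpha$. In a product of $k$ trees, the atoms of depth $j$ are the products of atoms of depth $j$. We use the same letter for a point of a tree and for the value of its variable. Conditioning on $x$ always means conditioning on the point.

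Let $x=(x_1,\dots,x_k)$ and $c=(c_1,\dots,c_k)$ be products of trees, with measures $\mu$ and $\varkappa$. Choose values $\hat x$ and $\hat c$ on their atoms of depth $n$.

\begin{thm}\label{t:proj}
Let $k\alpha\ge6$, $0<\ep<1$ and $n\ge n_0(\ep,k,\alpha,C_0)$. Let $X$ and $Z$ be independent random atoms of depth $n$ in the two products, with laws $\rho$ and $\varkappa'$. The law $\rho$ is arbitrary, while
\begin{equation}\label{eq:dens}
\varkappa'(A)\le2^{3l+1}\varkappa(A)\quad\mbox{for all atoms $A$ of depth $l$},\quad \ep n\le l\le n .
\end{equation}
Set $\widehat Y=\lfloor2^n\,\hat c(Z)\cdot\hat x(X)\rfloor$. Then
$$H(\widehat Y\mid Z)+\sum_X\rho(X)\log\frac{\rho(X)}{\mu(X)}\ \ge\ (1-3\ep)n .$$
\end{thm}

The rest of this section is the proof. The constants $C$ depend only on $k$, $\alpha$ and $C_0$.

Extend $\rho$ and $\varkappa'$ so that on each atom of depth $n$ they are multiples of $\mu$ and $\varkappa$. Let $x$, $c$, $U$ be independent, with laws $\rho$, $\varkappa'$ and Lebesgue measure on $[0,1]$. Put
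$$Y=c\cdot x,\qquad Y_j=\lfloor2^j(Y+U)\rfloor .$$
Then $H(\widehat Y\mid Z)\ge H(Y_n\mid c,U)-C$. It suffices to prove that, for $d\ge0$,
\begin{equation}\label{eq:goal}
\rho\le2^d\mu\quad\Longrightarrow\quad H(Y_n\mid c,U)\ge n-d-\tfrac52\ep n .
\end{equation}
Indeed, for a general $\rho$ let $d(X)$ be the least integer $d\ge0$ with $\rho(X)\le2^d\mu(X)$. Its mean exceeds the sum in the theorem by at most $2$. Condition on $d(X)$, which can only decrease the entropy. To the values $d\le n$ of probability at least $n^{-2}$ apply \eqref{eq:goal} with $d+2\log n$. The other values $d\le n$ have total probability at most $2/n$, and for $d>n$ the conclusion of \eqref{eq:goal} is trivial. {\bf From now on $\rho\le2^d\mu$.}

Let $\delta_j=2^{-j-1}$. For a signed measure $\nu$ on $\R$ let $\nu^z$ be its translate by $z$, and set
$$\|\nu\|_j=\delta_j^{-1}\int\big|\nu([y,y+\delta_j))\big|\,dy,\qquad V_j(\nu)=\|\nu-\nu^{\delta_j}\|_j .$$
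This seminorm is translation invariant and bounded by the total variation. If two random variables differ by at most $z$, their laws differ by at most $2z/\delta_j$ in $\|\cdot\|_j$. Iterating a translation, we get for a probability measure $\nu$
\begin{equation}\label{eq:iter}
V_j(\nu)\le\frac{\delta_j}{|z|}\,\|\nu-\nu^z\|_j+\frac{2|z|}{\delta_j},\qquad0<|z|\le\delta_j .
\end{equation}
Let $\nu_c$ be the law of $Y$ given $c$. The entropy of the probability vector $(p,1-p)$ is at least $1-|2p-1|$. Averaging over $U$ therefore gives
\begin{equation}\label{eq:bit}
H(Y_{j+1}\mid Y_j,c,U)\ge1-\tfrac12\,\E V_j(\nu_c).
\end{equation}

We choose a large integer $g$, then a much larger integer $m$, and then $n_0$. {\bf Fix an integer $j$ with}
\begin{equation}\label{eq:j}
\max(d,\ep n)\le j\le n-m .
\end{equation}
A {\it step} is a pair $(i,r)$ with $1\le i\le k$ and $r\in g\Z\cap[0,j]$. There are $N_j\ge kj/g$ steps. We use two families of $\sigma$-algebras.

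\smallskip
$\bullet$ $\ff_{i,r}$ is generated by $c$, $U$, $Y_{j-m}$, the points $x_{i+1},\dots,x_k$ and the atom of depth $r$ of $x_i$. These algebras increase if we let $i$ decrease and, for each $i$, let $r$ increase.

$\bullet$ $\cg_{i,r}$ is generated by the atoms of depth $j+m$ of $c_1,\dots,c_{i-1}$ and the atom of depth $j-r+g$ of $c_i$. These algebras increase in the opposite order.
\smallskip

Let $\nu_{i,r}$ be the law of $Y$ given $\ff_{i,r}$. We also use this notation with $r+m$ in place of $r$. Given $(c,U,x)$, draw $x'$ from the law of $x$ given $\ff_{i,r}$, and independently draw $c'$ from the law of $c$ given $\cg_{i,r}$. Call the step {\it good} at $(c,U,x)$ if each of the two events
\begin{equation}\label{eq:good}
|x_i'-x_i|\ge2^{-r-g},\qquad|c_i'-c_i|\ge2^{-(j-r)-2g}
\end{equation}
has conditional probability at least $1/2$.

\begin{lem}\label{l:good}
If $g$ is large, the probability that fewer than $N_j/16$ steps are good tends to $0$ as $n\to\infty$, uniformly in $j$.
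\end{lem}

{\bf Proof.} Two intervals of probability greater than $1/2$ intersect. So if the first condition fails, $x_i$ lies in an $\ff_{i,r}$-measurable interval of length $2^{1-r-g}$. Fix $c$, $U$ and one of the at most $C2^j$ values of $Y_{j-m}$. The interval is then determined by $x_{i+1},\dots,x_k$ and the atom of depth $r$ of $x_i$. Consider the event that the image of the atom of depth $r+g$ of $x_i$ meets it. This event is decided before the next step, and by \eqref{eq:tree} its conditional $\mu$-probability is at most $C2^{-\alpha g}$. Hence, for $\beta\ge3/8$ and $g$ large, it occurs at $\beta N_j$ or more steps with $\mu$-probability at most
$$2^{N_j}(C2^{-\alpha g})^{\beta N_j}\le2^{-0.98\,\beta\alpha gN_j}\le2^{-5.88\,\beta j}.$$
Take $\beta=3/8$, use $\rho\le2^j\mu$ and sum over the values of $Y_{j-m}$. The first condition fails at $3N_j/8$ or more steps with probability at most $C2^{2j-2.2j}$.

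The same argument applies to $c$, with the algebras $\cg_{i,r}$ and the measure $\varkappa$. The events involved depend only on the atom of depth $j+m$. By \eqref{eq:dens}, the second condition fails at $9N_j/16$ or more steps with probability at most $2^{3(j+m)+1-3.3j}$. Finally, $1-\frac38-\frac9{16}=\frac1{16}$. \hfill\qed

\medskip
The next lemma says that at a good step either $Y$ is uniform at the scale $2^{-j}$, or its digits near this scale carry information about $x_i$. Put
$$E_{i,r,j}=\E\|\nu_{i,r+m}-\nu_{i,r}\|_j .$$

\begin{lem}\label{l:shift}
We have $\ \E\big[V_j(\nu_{i,r});\ (i,r)\mbox{ is good}\big]\le C2^{-g}+C2^{3g}(E_{i,r,j}+2^{-m})$.
\end{lem}

{\bf Proof.} Condition on $x_{i+1},\dots,x_k$ and on the atom of depth $r$ of $x_i$. We prove the estimate for the conditional expectations and then average. Let $\bar x$ be a value of $x_i$ on that atom. The sum $c_i\bar x+\sum_{l>i}c_lx_l$ is now a function of $c$. Add it to $U$ modulo $1$. The new $U$ is again uniform and independent of $(c,c',x)$. By translation invariance we may thus assume that
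$$Y=\sum_{l<i}c_lx_l+c_i(x_i-\bar x).$$
Write $\nu=\nu_{i,r}$, $\nu_+=\nu_{i,r+m}$ and $W=Y_{j-m}$. Define $Y'$, $\nu'$, $\nu'_+$, $W'$ in the same way from $(c',U,x)$, which has the same law as $(c,U,x)$. By the definition of $\cg_{i,r}$,
$$Y'-Y=z(x)+{\mathcal O}(2^{-j-m}),\qquad z(x)=(c_i'-c_i)(x_i-\bar x),\qquad|z(x)|\le C2^{-j-g}.$$
Since $U$ is uniform, $\PP(W\ne W')\le C2^{-m}$.

Fix also $c$, $c'$, $U$ and the atom of depth $r+m$ of $x_i$. Then $z(x)$ is constant up to $C2^{-j-m}$. The measures $\nu_+$ and $\nu_+'$ are the images under $Y$ and $Y'$ of the law of $x$, conditioned on the values of $W$ and $W'$ respectively. For two events $A$, $A'$ the total variation satisfies
$$\PP(A)\,\big\|\PP(\cdot\mid A)-\PP(\cdot\mid A')\big\|\le2\,\PP(A\triangle A').$$
Apply this to $A=\{W=w\}$ and $A'=\{W'=w\}$, sum over $w$ and average. We get $\E\|\nu'_+-\nu_+^{z(x)}\|_j\le C2^{-m}$, and therefore
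$$\E\|\nu'-\nu^{z(x)}\|_j\le2E_{i,r,j}+C2^{-m}.$$

This estimate also holds with $x'$ in place of $x$. The points $x$ and $x'$ give the same $W$, hence the same $\nu$. Outside an event of probability $C2^{-m}$ they also give the same $W'$, hence the same $\nu'$. Thus
$$\E\|\nu-\nu^{z}\|_j\le4E_{i,r,j}+C2^{-m},\qquad z=(c_i'-c_i)(x_i'-x_i).$$
Always $|z|\le C2^{-j-g}$. At a good step $|z|\ge2^{-j-3g}$ with conditional probability at least $1/4$, by \eqref{eq:good}. Now apply \eqref{eq:iter}. \hfill\qed

\begin{lem}\label{l:info}
For fixed $(i,r)$ we have $\sum_jE_{i,r,j}\le C(n2^{-m}+m\sqrt n\,)$.
\end{lem}

{\bf Proof.} Let $H_l$ be the entropy of the atom of depth $r+m$ of $x_i$, given $c$, $U$, $Y_l$, $x_{i+1},\dots,x_k$ and the atom of depth $r$ of $x_i$. It is non-increasing in $l$, and $0\le H_l\le Cm$. Round $Y+U$ to the grid of mesh $2^{-j-m}$ and use Pinsker's inequality. This gives
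$$E_{i,r,j}\le C2^{-m}+C(H_{j-m}-H_{j+m})^{1/2}.$$
Since $\sum_j(H_{j-m}-H_{j+m})\le Cm^2$, the Cauchy--Schwarz inequality finishes the proof. \hfill\qed

\medskip
{\it Proof of Theorem} \ref{t:proj}. For fixed $j$ the measures $\nu_{i,r}$ form a martingale. Stop it at the first step where $V_j\le\ep$, or at the last step if there is none. The mean of the stopped measure given $c$ is $\nu_c$. Since $V_j$ is convex and at most $2$, Lemma \ref{l:good} gives
$$\E V_j(\nu_c)\le\ep+o(1)+\frac{32}{\ep N_j}\sum_{(i,r)}\E\big[V_j(\nu_{i,r});\ (i,r)\mbox{ is good}\big].$$
Sum over the range \eqref{eq:j}. We have $N_j\ge k\ep n/g$, and at most $2kn/g$ pairs $(i,r)$ occur. By Lemmas \ref{l:shift} and \ref{l:info},
$$\sum_j\E V_j(\nu_c)\le\ep n+o(n)+C\ep^{-1}2^{-g}n+C\ep^{-2}2^{3g}(n2^{-m}+m\sqrt n\,).$$
This is at most $2\ep n$ if $g$, $m$ and $n_0$ are chosen large in this order. Adding the inequalities \eqref{eq:bit}, we obtain $H(Y_n\mid c,U)\ge n-m-d-2\ep n$. This proves \eqref{eq:goal}. \hfill\qed

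\section{A mean value theorem for bilinear phases}

By a {\it phase} we mean a function
$$\Delta(a,x)=\int_0^a\!\!\int_0^x\omega(y,y')\,dy'\,dy,$$
where $\omega$ is continuous and nowhere zero on $\R^2$.

\begin{thm}\label{t:mean}
Let $k\alpha\ge6$. Let $a=(a_1,\dots,a_k)$ and $x=(x_1,\dots,x_k)$ be independent products of trees, and let $b$ be an independent copy of $a$. Given phases $\Delta_i$ and a measurable real function $\Theta$ of the point $a$, set
$$S(a,x)=\Theta(a)+\sum_{i=1}^k\Delta_i(a_i,x_i).$$
Then for every $\ep>0$ there is $C_\ep$, independent of $\Theta$, such that
$$\PP\big(|S(a,x)-S(b,x)|\le\delta\big)\le C_\ep\,\delta^{1-\ep},\qquad0<\delta\le1 .$$
\end{thm}

{\bf Proof.} Let $L$ be a large integer and $\Psi(y)=2^L\max(0,1-2^L|y|)$. For atoms $A$, $B$ of the first product put
$$q_x(A,B)=\E\big[\Psi(S(a,x)-S(b,x))\mid x,\ a\in A,\ b\in B\big],\qquad q_x(A)=q_x(A,A).$$
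The function $\Psi$ is positive definite, so
\begin{equation}\label{eq:CS}
0\le q_x(A,B)\le\sqrt{q_x(A)\,q_x(B)} .
\end{equation}
Let $Q(r)\le2^L$ be the mean of $q_x(A)$ over $x$ and over the atoms $A$ of depth $r$. As $\ep$ is arbitrary, it is enough to show that $Q(0)\le2^{4\ep L}$ for large $L$. {\bf Assume the contrary.} Choose $r\ge0$ which maximizes $2^{-r}Q(r)$. Then
\begin{equation}\label{eq:r}
Q(r)>2^{r+4\ep L},\qquad Q(r+l)\le2^lQ(r)\quad(l\ge0).
\end{equation}
In particular $N=L-r$ is positive. Fix a large integer $n$, independent of $L$ and $\Theta$.

\smallskip
{\it Step $1$: the leading digits do not resonate.} Let $\PP_r$ be the law of $(V,a,b,x)$, where $V$ is a random atom of depth $r$, the points $a$, $b$ are drawn independently from $V$, and $x$ is independent of all three. Let $\QQ$ have the density $\Psi(S(a,x)-S(b,x))/Q(r)$ with respect to $\PP_r$. Denote by $A_l$, $B_l$ the atoms of depth $r+l$ of $a$, $b$.

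The triple $(V,A_l,x)$ has the density $q_x(A_l,V)/Q(r)$. On the event $q_x(A_l)>2^{3l}q_x(V)$ we have $q_x(A_l,V)\le2^{-3l/2}q_x(A_l)$ by \eqref{eq:CS}. So by \eqref{eq:r}
$$\QQ\big(q_x(A_l)>2^{3l}q_x(V)\big)\le2^{-3l/2}\,\frac{Q(r+l)}{Q(r)}\le2^{-l/2}.$$
The same holds for $B_l$. Let ${\mathcal E}$ be the event that $q_x(A_l)$ and $q_x(B_l)$ are at most $2^{3l}q_x(V)$ for all $l\in[\ep n,n]$. For large $n$ we have $\QQ({\mathcal E})\ge7/8$. Hence the event ${\mathcal E}\cap\{\QQ({\mathcal E}\mid V,x)\ge1/2\}$ has probability at least $1/2$. Let $\QQ'$ be $\QQ$ conditioned on this event. It has three properties.

\smallskip
(i) Almost surely $|S(a,x)-S(b,x)|\le2^{-L}$.

(ii) For $\ep n\le l\le n$, the law of $(A_l,B_l)$ given $(V,x)$ is at most $2^{3l+1}$ times the corresponding law under $\PP_r$. This follows from \eqref{eq:CS}.

(iii) The density of $\QQ'$ with respect to $\PP_r$ is at most $2^{L+1}/Q(r)$. So the relative entropy satisfies
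\begin{equation}\label{eq:upper}
\KL(\QQ'\,\|\,\PP_r)\le N+1-4\ep L .
\end{equation}
All entropies below refer to $\QQ'$.

\smallskip
{\it Step $2$: splitting into scales.} Let $\mu$ be the law of $x$ under $\PP_r$, and let $X_p$ be the atom of depth $pn$ of $x$. Put $Z=(A_n,B_n)$. Let $\KL_p$ be the mean relative entropy of the law of $X_{p+1}$ given $(V,X_p)$ with respect to $\mu(\cdot\mid X_p)$. The chain rule gives
\begin{equation}\label{eq:chain}
\KL(\QQ'\,\|\,\PP_r)\ge\sum_{0\le p\le N/n-1}\Big(\KL_p+I(X_{p+1};a,b\mid V,X_p)\Big).
\end{equation}
Choose a value $\bar x$ of $x$ on each atom $X_p$, and put
$$c_i=2^r\int_{b_i}^{a_i}\omega_i(y,\bar x_i)\,dy,\qquad\tilde x_i=2^{pn}(x_i-\bar x_i).$$
For fixed $(V,X_p)$ these are trees with respect to $\PP_r$, with the exponent $\alpha$ and a uniform constant. If $p$ is large in terms of $n$, the uniform continuity of the $\omega_i$ gives
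$$2^{r+pn}\big[S(a,x)-S(b,x)-S(a,\bar x)+S(b,\bar x)\big]=c\cdot\tilde x+{\mathcal O}(2^{-n}).$$
Since $2^{r+pn-L}\le2^{-n}$, property (i) shows that $(a,b,X_p)$ determines $c\cdot\tilde x$ up to ${\mathcal O}(2^{-n})$. Let $\widehat Y$ be the function of $(Z,X_{p+1})$ defined from $c$ and $\tilde x$ as in Theorem \ref{t:proj}. It takes boundedly many values once $(a,b,X_p)$ is given. Therefore
\begin{equation}\label{eq:mi}
I(X_{p+1};a,b\mid V,X_p)\ge I(\widehat Y;a,b\mid V,X_p,Z)\ge H(\widehat Y\mid V,X_p,Z)-C,
\end{equation}
where $C$ does not depend on $n$.

\smallskip
{\it Step $3$: independence at most scales.} We have
$$\sum_pI(X_{p+1};Z\mid V,X_p)\le H(Z\mid V)\le Cn .$$
So for any $\ep'>0$ all but $Cn/\ep'$ of the terms are at most $\ep'$. For such $p$, Pinsker's inequality shows that the law of $(X_{p+1},Z)$ given $(V,X_p)$ is on average within $C\sqrt{\ep'}$ of the product of its marginals. The number of values of this pair is bounded in terms of $n$. Hence, if $\ep'$ is small in terms of $n$, replacing the law by this product changes $H(\widehat Y\mid V,X_p,Z)$ by at most $1$.

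The law of $Z$ given $(V,X_p)$ is a mixture of the laws in (ii), so it satisfies \eqref{eq:dens}. Theorem \ref{t:proj} applies for each value of $(V,X_p)$, and gives
$$\KL_p+H(\widehat Y\mid V,X_p,Z)\ge(1-3\ep)n-1 .$$
This and \eqref{eq:mi} hold for all $p$ in \eqref{eq:chain}, apart from a number of exceptions bounded independently of $L$. The exceptional terms are non-negative. If $n$ is large enough, we conclude that
$$\KL(\QQ'\,\|\,\PP_r)\ge(1-\tfrac72\ep)N-C_n\ge N-\tfrac72\ep L-C_n .$$
For large $L$ this contradicts \eqref{eq:upper}. \hfill\qed

\medskip
To absorb the factor $\delta^{-\ep}$ we need a power saving at every frequency, however small. The next lemma is proved in the Appendix.

\begin{lem}\label{l:decay}
Let $a$ and $x$ be independent trees and let $\Delta$ be a phase. Then for every measurable function $\varphi$ of the point $a$ with $|\varphi|\le1$ we have
$$\E_x\big|\E_a\,\varphi(a)\,e^{\ii\xi\Delta(a,x)}\big|\le C|\xi|^{-\ep_0},\qquad|\xi|\ge1 .$$
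Here $C$ and $\ep_0>0$ depend only on $\alpha$, $C_0$ and the upper and lower bounds for $|\omega|$ on $[-C_0,C_0]^2$.
\end{lem}

\section{The symbolic model -- definitions and assumptions}

From now on logarithms are natural. Consider a transitive subshift of finite type which is not a single cycle. Let $\Sigma^+$ be the space of its futures $y_0y_1\ldots$ and $\Sigma^-$ the space of its pasts $\ldots y_{-1}y_0$. For a word $w=i_0\ldots i_n$, the cylinder $[w]^+\subset\Sigma^+$ consists of the futures beginning with $w$, and $[w]^-\subset\Sigma^-$ of the pasts ending with $w$. In a concatenation $ww'$ or $wy$ the last symbol of $w$ must equal the first symbol of what follows, and the two are identified. Sums over words are restricted to admissible concatenations. For a function $f$ on $\Sigma^+$ we put
$$f^n=f+f\circ\sigma+\dots+f\circ\sigma^{n-1},\qquad f_w(y)=f^n(wy).$$

We are given H\"older functions $\tau>0$, $u>0$ and $f$ on $\Sigma^+$, whose sums over periodic orbits are $\lambda$, $\lambda^u$ and $\lambda_F$. Define the {\it size} of a word by $|w|=\max_ye^{-u_w(y)}$. Adding a symbol at either end decreases the size, and multiplies it by at least some constant $c_0>0$. For $R\ge1$ let $\ww_R$ be the set of words with $c_0/R\le|w|\le1/R$.

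We work under the following {\bf Standing Assumptions}. There are continuous functions $x:\Sigma^+\to\R$ and $a:\Sigma^-\to\R$, and a phase $\Delta_i$ for each symbol $i$, such that:

\smallskip
(A) The sets $x([w]^+)$ and $a([w]^-)$ have diameter at most $C|w|$. An interval of length $1/R$ meets them for at most $C$ words $w\in\ww_R$.

\smallskip
(B) For every word $w$, with last symbol $i$, there are numbers $t_w$ and $a_w$, the latter within $C|w|$ of $a([w]^-)$, such that
$$\tau_w(y)=t_w+\Delta_i(a_w,x(y)).$$

\begin{lem}\label{l:model}
The flow on $\Lambda$ has a symbolic model satisfying the Standing Assumptions. Apart from finitely many exceptions, its primitive periodic orbits correspond bijectively to the primitive closed orbits in $\Lambda$.
\end{lem}

This is also proved in the Appendix. Sects. 5--7 use only (A) and (B).

The space $C^\theta$ consists of the functions $\varphi$ whose oscillation on each $[w]^+$ is at most a constant times $|w|^\theta$. The least such constant is denoted by $|\varphi|_\theta$. By (A) and (B) the functions $\tau_w$ have uniformly bounded seminorms $|\cdot|_1$. Summing a geometric series, the functions $f_w$ have uniformly bounded seminorms $|\cdot|_\theta$.

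Replacing $f$ by $f-P\tau$, {\bf we assume that $P=0$}. Put $\mm(w)=\max_ye^{f_w(y)}$. Let $\mu^\pm$ be the projections to $\Sigma^\pm$ of the Gibbs measure of $f$. Then $\mu^\pm([w]^\pm)\asymp\mm(w)$ and $\mm(ww')\asymp\mm(w)\mm(w')$. Every word can be completed to a periodic orbit by boundedly many symbols, so \eqref{eq:ac} gives
\begin{equation}\label{eq:word}
\mm(w)\le C|w|^\alpha,\qquad\tau_w\le\chi^{-1}\log(1/|w|)+C .
\end{equation}
Moreover, for all $R$ and $t$,
\begin{equation}\label{eq:mass}
\sum_{w\in\ww_R}\mm(w)\le C,\qquad\sum_{w:\ t\le\min\tau_w\le t+1}\mm(w)\le C,
\end{equation}
because in each sum the cylinders have bounded overlap.

\begin{lem}\label{l:trees}
For each symbol $i$, the spaces $[i]^+$ and $[i]^-$, with the normalized measures $\mu^+$, $\mu^-$ and the variables $x$, $a$, are trees with the exponent $\alpha$.
\end{lem}

{\bf Proof.} As the atom of depth $j$ of a sequence take the cylinder of its shortest initial (respectively final) word of size at most $2^{-j}$. Only the second inequality in \eqref{eq:tree} needs a comment. By (A), an interval of length $2^{-l}$, $l\ge j$, meets the images of boundedly many atoms of depth $l$. By \eqref{eq:word}, each has relative measure at most $C2^{-\alpha(l-j)}$ in its atom of depth $j$. \hfill\qed

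\section{Estimates for Ruelle operators in the mean}

{\bf Fix $k=\lceil3/\alpha\rceil$}, so that $k\le4/\alpha$. Choose a point $y_w\in[w]^+$ for each word $w$, and write $\Phi_w^s(y)=f_w(y)-s\tau_w(y)$. Given a subset $\ww\subset\ww_R$, define
$$D(s;w_1,w_4)=\sum_{w_2,w_3\in\ww}\exp\Big(\Phi^s_{w_1}(y_{w_2})+\Phi^s_{w_2}(y_{w_3})+\Phi^s_{w_3}(y_{w_4})\Big),$$
$$\dd(s)=\sum_{w_1,w_4\in\ww}\mm(w_4)\,|D(s;w_1,w_4)| .$$
Thus $\dd(s)$ measures the cancellation in a block of four consecutive words when the two outer words are frozen. The iterates of $L_{f-s\tau}$ and the sums over periodic points will be bounded by powers of $\dd(s)$. By \eqref{eq:mass}, $\dd(\ii\xi)\le C$ for real $\xi$. All constants below are independent of $R$ and $\ww$.

\begin{thm}\label{t:ruelle}
{\rm (a)} Let $\eta\ge0$ and $\ep>0$. For $1\le T\le R$ and $-\eta\le\beta\le1$ we have
$$\int_{-T}^T\dd(\beta+\ii\xi)^{2k}\,d\xi\le C_\ep\,T^\ep R^{6k\eta/\chi},$$
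uniformly for bounded $\eta$.

{\rm (b)} There is $\ep_1>0$ such that $\dd(\ii\xi)\le C(|\xi|^{-\ep_1}+|\xi|/R)$ for $1\le|\xi|\le R$.
\end{thm}

{\bf Proof.} Each cylinder $[w]^\pm$, $w\in\ww_R$, meets boundedly many others. So $\ww$ splits into boundedly many classes, in each of which the first and last symbols are fixed, the cylinders $[w]^+$ are disjoint, and so are the cylinders $[w]^-$. By the triangle inequality we may restrict each of $w_1,\dots,w_4$ to one class.

(a) By \eqref{eq:word}, each term of $D(\beta+\ii\xi;w_1,w_4)$ is $e^{-\ii\xi\ell}$ times an amplitude which is independent of $\xi$ and bounded by $CR^{3\eta/\chi}\mm(w_1)\mm(w_2)\mm(w_3)$. By (B), with two fixed phases $\Delta$, $\Delta'$,
$$\ell=t_{w_1}+\big[\tau_{w_2}(y_{w_3})+t_{w_3}\big]+\Delta(a_{w_1},x(y_{w_2}))+\Delta'(a_{w_3},x(y_{w_4})).$$
By the Cauchy--Schwarz inequality,
$$\dd^2\le C\sum_{w_1,w_4}\mm(w_1)\mm(w_4)\,|D/\mm(w_1)|^2 .$$
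Raise this to the power $k$. Integrate it against $\psi(\xi/T)$, where $\psi\ge0$ is integrable, at least $1$ on $[-1,1]$, and has Fourier transform supported in $[-1,1]$. The integral in (a) is then at most
$$CTR^{6k\eta/\chi}\sum\prod\mm(w).$$
This sum is over $k$ pairs $(w_1,w_4)$, each with two choices of $(w_2,w_3)$, and the product is over all $6k$ words. It is restricted by the condition that the two resulting sums of $k$ numbers $\ell$ differ by at most $1/T$. In that difference the terms $t_{w_1}$ cancel.

Represent the words by the cylinders $[w_1]^-$, $[w_2]^+$, $[w_3]^-$, $[w_4]^+$ in independent copies of the trees of Lemma \ref{l:trees}. On these cylinders the arguments of $\Delta$ and $\Delta'$ differ from the variables of the trees by ${\mathcal O}(1/R)$. Apply Theorem \ref{t:mean} with $2k$ coordinates, noting that $2k\alpha\ge6$. The trees of the words $w_2$, $w_3$ play the role of $a$, and those of $w_1$, $w_4$ the role of $x$. (A phase with its arguments interchanged is again a phase.) For $\Theta$ take the sum of the square brackets, extended by zero off the cylinders. With $\delta=C/T$ we get $\sum\prod\mm(w)\le C_\ep T^{\ep-1}$, which proves (a).

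(b) Fix $w_1$ and $w_2$. By \eqref{eq:mass} it suffices to bound, for $|\varphi|\le1$,
$$\sum_{w_4}\mm(w_4)\Big|\sum_{w_3}\varphi(w_3)\,e^{f_{w_3}(y_{w_4})}\,e^{-\ii\xi\Delta'(a_{w_3},x(y_{w_4}))}\Big| .$$
Let $j=\lfloor\frac12\log_2|\xi|\rfloor$. Group the words $w_4$ according to the atom $A$ of depth $j$ containing $[w_4]^+$. On $A$ each function $f_{w_3}$ is constant up to ${\mathcal O}(2^{-\theta j})$. Replacing the arguments of $\Delta'$ by the variables of the trees costs ${\mathcal O}(|\xi|/R)$. For $\bar x\in x(A)$, the difference $\Delta'(a,x)-\Delta'(a,\bar x)$ is $2^{-j}$ times a phase in $a$ and $2^j(x-\bar x)$, with uniform bounds for its density $\omega$. Apply Lemma \ref{l:decay} to the tree $A$ at the frequency $2^{-j}\xi$, and average over $A$. \hfill\qed

\section{Density of the resonances}

Here we prove Theorem \ref{t:density}. Let $T$ be large, and let $s$ be a resonance with $\Re s\ge-\eta$ and $|\Im s|\le T$. Then $\Re s\le0$. Let $\varphi\in C^\theta$ satisfy $L_{f-s\tau}\varphi=\varphi$ and $\|\varphi\|_\infty=1$.

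For $R>1$ let $\ww\subset\ww_R$ consist of the shortest final words of size at most $1/R$ of all pasts. Each past ends with exactly one of them. Iterating the eigenvalue equation along each inverse branch until it reaches $\ww$, we get
\begin{equation}\label{eq:eig}
\varphi(y)=\sum_{w\in\ww}e^{\Phi^s_w(y)}\varphi(wy).
\end{equation}
By \eqref{eq:word} and \eqref{eq:mass}, the moduli of the weights add up to at most $CR^{\eta/\chi}$. Using $|e^{\ii z}-1|\le2|z|^\theta$ for real $z$, we deduce that
$$|\varphi|_\theta\le CR^{\eta/\chi}\big(T^\theta+R^{-\theta}|\varphi|_\theta\big).$$
Since $\eta<\theta\chi$, a large fixed $R$ gives $|\varphi|_\theta\le CT^\theta$.

Now take $R=T^2$ and iterate \eqref{eq:eig} $4k$ times. This expresses $\varphi(y)$ as a sum over $w_1,\dots,w_{4k}\in\ww$. In each term replace the argument of $\varphi$ by $y_{w_1}$, and for $l<4k$ replace the argument of $\Phi^s_{w_l}$ by $y_{w_{l+1}}$. The total error is at most $CR^{4k\eta/\chi}T^{-\theta}$. It tends to zero, because
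$$8k\eta/\chi\le32\eta/(\alpha\chi)<\theta .$$
Divide the words into $k$ consecutive groups of four, and sum first over the two middle words of each group. The result is $1\le CR^{k\eta/\chi}\dd(s)^k+o(1)$. Hence
$$\dd(s)^{2k}\ge C^{-1}R^{-2k\eta/\chi}.$$

The function $\dd$ is a sum of moduli of entire functions, so $\dd^{2k}$ is subharmonic. Take a maximal $1$-separated set of such resonances, and integrate $\dd^{2k}$ over the discs of radius $1/\log T$ around them. By Theorem \ref{t:ruelle}(a), with $\eta+1/\log T$ in place of $\eta$, the number of points is at most
$$C_\ep(\log T)^2\,T^\ep R^{8k\eta/\chi}\le C'_\ep\,T^{64\eta/(\alpha\chi)+2\ep}.$$
This proves Theorem \ref{t:density}. \hfill\qed

\section{Applications}

\subsection{The sum formula in short intervals}

Let $g$ be a H\"older function on $\Sigma^+$ whose periodic sums are $\lambda_G$. Decreasing $\theta$, we may assume that $g\in C^\theta$. Consider the measure
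$$\nu_g=\sum_{n\ge1}\ \sum_{\sigma^ny=y}g(y)\,e^{f^n(y)}\,\boldsymbol\delta_{\tau^n(y)}$$
on $\R$, where $\boldsymbol\delta_t$ is the unit mass at $t$. Let $\nu_1$ be the same measure with $g=1$. Then $|\nu_g|\le C\nu_1$, and $\nu_1([t,t+1])\le C$ by \eqref{eq:mass}.

Fix a Schwartz function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\psi_T(t)=T\psi(Tt)$.

\begin{prop}\label{p:window}
There is $\ep_2>0$ such that for large $t$, for $2\le T\le e^{\alpha\chi t/38}$ and for every $\ep>0$,
\begin{equation}\label{eq:up}
\int\frac{T\,d\nu_1(z)}{1+T^2(z-t)^2}\le C_\ep T^\ep,
\end{equation}
\begin{equation}\label{eq:osc}
|\nu_g*(\psi_{2T}-\psi_T)(t)|\le CT^{-\ep_2}.
\end{equation}
\end{prop}

{\bf Proof.} The periodic points with $|\tau^n(y)-t|>1$ contribute ${\mathcal O}(1/T)$ to both expressions, even in absolute value. So we may keep or discard any of them.

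Put $R=4T^{21/20}$ and $K=4(2k+1)\le36/\alpha$. Let $\ww\subset\ww_R$ consist of the shortest initial words of size at most $1/R$ of all futures. By \eqref{eq:word}, the time spent along $K$ consecutive words of $\ww$ is at most
$$\frac{37.8}{\alpha\chi}\log T+C<t-1 .$$
So if $\sigma^ny=y$ and $|\tau^n(y)-t|\le1$, then $y_0\ldots y_n=w_1\cdots w_Kv$ for unique words $w_l\in\ww$ and a word $v$ with $|\min\tau_v-t|\le C\log T$. We keep exactly the periodic points which have such a decomposition. By \eqref{eq:mass}, the sum of $\mm(v)$ over these words $v$ is at most $C\log T$.

Replace $\tau^n(y)$ by
$$\sum_{l<K}\tau_{w_l}(y_{w_{l+1}})+\tau_{w_Kv}(y_{w_1}),$$
replace $f^n(y)$ by the analogous expression, and replace $g(y)$ by $g(y_{w_1})$. Call the resulting measures $\tilde\nu_g$ and $\tilde\nu_1$. Each atom has moved by ${\mathcal O}(1/R)$, and its mass has changed by ${\mathcal O}(R^{-\theta})e^{f^n(y)}$. Summing first over the two middle words in each group of four, we find
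$$\Big|\int e^{-\ii\xi z}\,d\tilde\nu_g(z)\Big|\le C\log T\ \dd(\ii\xi)^{2k+1},$$
and the same bound for $\tilde\nu_1$.

The function $(1+z^2)^{-1}$ is comparable to its convolution with a Fej\'er kernel, whose Fourier transform is supported in $[-1,1]$. So Fourier inversion and Theorem \ref{t:ruelle}(a), with $\eta=0$, give \eqref{eq:up} for $\tilde\nu_1$, and hence for $\nu_1$.

The Fourier transform of $\psi_{2T}-\psi_T$ is bounded and supported in $T\le|\xi|\le4T$. Estimate one factor $\dd$ by Theorem \ref{t:ruelle}(b) and the other $2k$ by Theorem \ref{t:ruelle}(a). This gives
$$|\tilde\nu_g*(\psi_{2T}-\psi_T)(t)|\le C_\ep T^\ep\big(T^{-\ep_1}+T^{-1/20}\big).$$
By \eqref{eq:up}, returning to $\nu_g$ costs at most $C_\ep T^\ep(T/R+R^{-\theta})$. Taking $\ep$ small, we obtain \eqref{eq:osc}. \hfill\qed

\medskip
Notice that the small exponent $\ep_0$ of Lemma \ref{l:decay} affects $\ep_2$, but not the range of $T$.

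\medskip
{\it Proof of Theorem} \ref{t:HO}. We prove \eqref{eq:HO} with $\kappa=\alpha\chi/39$, for every model satisfying the Standing Assumptions.

By \eqref{eq:up} the atoms of $\nu_1$ tend to zero exponentially fast, while $\nu_1$ has infinite mass because $P=0$. So the periods do not lie in a discrete subgroup of $\R$, and the suspended flow is weak mixing. We use the classical theorem for such flows (\cite{Pa}, \cite[Chapters 6 and 7]{PP}): for each {\it fixed} $\delta>0$,
$$\nu_g((t,t+\delta])\to\delta\int G\,d\mu_F\quad\mbox{as }t\to\infty .$$
Hence $\nu_g*\psi_{T_0}(t)\to\int G\,d\mu_F$ for each fixed $T_0$.

Let $J=(t,t+\delta]$, and let $T$ be the largest power of $2$ not exceeding $e^{\alpha\chi t/38}$. Take $T_0$ to be a power of $2$. Summing \eqref{eq:osc} over the powers of $2$ from $T_0$ to $T/2$, we get
$$\nu_g*\psi_T=\nu_g*\psi_{T_0}+{\mathcal O}(T_0^{-\ep_2})\quad\mbox{on }J .$$
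Since $T_0$ is arbitrary, $\nu_g*\psi_T=\int G\,d\mu_F+o(1)$ uniformly on $J$. Next,
$$\Big|1_J(z)-\int_J\psi_T(z'-z)\,dz'\Big|\le\frac C{1+T^2(z-t)^2}+\frac C{1+T^2(z-t-\delta)^2}.$$
By \eqref{eq:up}, therefore,
$$\nu_g(J)=\delta\Big(\int G\,d\mu_F+o(1)\Big)+{\mathcal O}(T^{\ep-1}).$$
For small $\ep$ the last term is $o(\delta)$ whenever $\delta\ge e^{-\alpha\chi t/39}$.

Finally, $\nu_g(J)$ is the sum of $\lambda_G(\gamma)e^{l\lambda_F(\gamma)}$ over the pairs $(\gamma,l)$ with $l\lambda(\gamma)\in J$. Since $\lambda_F\le-\alpha\chi\lambda$, the terms with $l\ge2$ contribute ${\mathcal O}(te^{-\alpha\chi t/2})=o(\delta)$. The finitely many exceptional orbits of Lemma \ref{l:model} do not occur with $l=1$ when $t$ is large. \hfill\qed

\subsection{The counting function and the gaps between periods}

{\it Proof of Theorem} \ref{t:count}. (a) Cut $(t,t+\delta]$ into intervals whose lengths lie between $e^{-\alpha\chi t/40}$ and twice this number. On each of them $\lambda(\gamma)e^{-P\lambda(\gamma)}$ is constant up to a factor $1+o(1)$. Apply Theorem \ref{t:HO} with $G=1$ and add.

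(b) We pass to a subsystem on which the expansion rate is almost constant. Let $\bar\tau$ and $\bar u$ be the means of $\tau$ and $u$ for the Gibbs measure of $-h\tau$. This measure has entropy $h\bar\tau$. By the Shannon--McMillan--Breiman theorem and the ergodic theorem, for arbitrarily large $n$ there are $e^{n(h\bar\tau+o(1))}$ words $w=i_0\ldots i_n$, all beginning and ending with one fixed symbol, such that
$$\tau_w=n(\bar\tau+o(1)),\qquad u_w=n(\bar u+o(1)).$$
Their free concatenations form a full shift, which inherits (A) and (B). Its suspension has entropy $h'=h+o(1)$. For the weight $F=0$ its constants \eqref{eq:ac} satisfy $\alpha'\chi'=h+o(1)$. Fix $n$ so large that $\alpha'\chi'/39>h/40$ and $h'>3h/4$.

By the proof of Theorem \ref{t:HO}, for large $t$ this subsystem has at least $e^{2ht/3}$ primitive periodic orbits with period in $(t,t+e^{-ht/40}]$. Each gives a closed orbit of the flow, possibly iterated, and at most ${\mathcal O}(t)$ of them give the same one. The flow has only ${\mathcal O}(te^{ht/2})$ iterated orbits of period at most $t+1$. So one of these closed orbits is primitive. \hfill\qed

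\section{Appendix: Proofs of Lemmas \ref{l:decay} and \ref{l:model}}

\noindent
{\it Proof of Lemma} \ref{l:decay}. Let $\zeta>0$ be a small constant, and choose the integer $n$ so that $\zeta/2<|\xi|2^{-n}\le\zeta$. Let $m$ be a large integer, to be fixed below. For each atom $V$ of the first tree choose a value $a_V$, and put
$$F_V(y)=\E_a\big[\varphi(a)\,e^{\ii\xi(\Delta(a,y)-\Delta(a_V,y))}\mid V\big].$$
For an atom $X$ of depth $j$ of the second tree put
$$\|F\|_X=\sup|F|+2^{m/2-j}\Lip(F),$$
both terms being taken on the convex hull of $x(X)$.

Let $V$ have depth $n-j$ and let $X$ have depth $j$. Let $V'\subset V$ and $X'\subset X$ be random atoms $m$ levels deeper, and set ${\mathcal N}^2=\E_{V'}\|F_{V'}\|_X^2$. We have
$$F_V(y)=\E_{V'}\,e^{\ii\xi(\Delta(a_{V'},y)-\Delta(a_V,y))}F_{V'}(y).$$
For small $\zeta$ the exponents have Lipschitz constant at most $2^j$. Hence $\Lip(F_V)\le2^{j+1}{\mathcal N}$ on the hull of $x(X)$. Let $z(a)$ be the value of $F_{V'}$ at a fixed point of $x(X)$, where $V'$ is the atom containing $a$. For every point $x\in X'$ we then get
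$$\|F_V\|_{X'}\le\big|\E_a\big[e^{\ii\xi\Delta(a,x)}z(a)\mid V\big]\big|+C2^{-m/2}{\mathcal N}.$$

Consider the operator from $L^2(V)$ to $L^2(X)$ with kernel $e^{\ii\xi\Delta(a,x)}$, the measures being normalized. The fourth power of its norm is at most
$$\E\cos\Big(\xi\int_{a'}^a\!\int_{x'}^x\omega\Big),$$
where $a,a'\in V$ and $x,x'\in X$ are independent. For small $\zeta$ the argument of the cosine is at most $1$ in modulus. By \eqref{eq:tree} its modulus is bounded below with probability at least $1/2$. So the norm is at most $1-2c_1$, where $c_1>0$ does not depend on $m$. Fixing $m$ large, we obtain
$$\E_{X'}\|F_V\|_{X'}^2\le(1-c_1)^2\,\E_{V'}\|F_{V'}\|_X^2 .$$

Average this over $V$ and $X$, and iterate it for $j=0,m,2m,\dots$ as long as $j\le n$. For $j=0$ the right-hand side is bounded. At the last step the left-hand side bounds the square of the expression in the lemma. That expression is therefore at most $C(1-c_1)^{n/m}$. \hfill\qed

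\bigskip
\noindent
{\it Proof of Lemma} \ref{l:model}. We use two standard facts about hyperbolic sets in dimension three. First, the traces of the local weak stable and weak unstable laminations on a small transversal disc extend to two transversal $C^1$ foliations (\cite{HP}, \cite[Appendix 1]{PT}). Second, there are arbitrarily small Markov families $\{R_i\}$ in such discs, each $R_i$ being the part of $\Lambda$ in a quadrilateral with two stable and two unstable sides (\cite{Rat}, \cite{B}, \cite[Appendix 2]{PT}). A closed orbit which avoids the sides has exactly one code. The sides lie in finitely many weak leaves, and each leaf contains at most one closed orbit. This proves the second assertion.

On the disc containing $R_i$ choose $C^1$ coordinates $(x,a)$, centred at a point of $R_i$, in which the stable traces are $x={\rm const}$ and the unstable traces are $a={\rm const}$. On $R_i$ the coordinate $x$ depends only on the future itinerary, and $a$ only on the past one. These are the functions $x$ and $a$.

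Let $u$ be the logarithm of the unstable derivative of the return map, in an adapted metric and after projection along stable leaves. The return maps preserve the area form $d\vartheta$. So, up to a bounded factor, the stable contraction along a word is the inverse of the unstable expansion. By bounded distortion, $x([w]^+)$ and $a([w]^-)$ have diameter comparable to $|w|$. Fix in each $R_i$ a point off the sides. Its images under the corresponding branches give points of these sets, and by bounded distortion again, two such points belonging to disjoint cylinders of $\ww_R$ in one rectangle are at least $1/(CR)$ apart. As each cylinder of $\ww_R$ meets boundedly many others, (A) follows.

Over the disc containing $R_i$ use the time $t$ as a third coordinate. Then $\vartheta=dt+\vartheta_i$, where $\vartheta_i$ is a form on the disc and $d\vartheta_i$ is an area form. In the coordinates $(x,a)$ the latter has a continuous non-vanishing density $\omega_i$, which we extend to $\R^2$. Strong stable and strong unstable leaves are tangent to $\ker\vartheta$, so $dt=-\vartheta_i$ along them.

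Take the strong unstable leaf through the centre of $R_i$, and the strong stable leaves through its points in $\Lambda$. The return time $\tau$ between these sections depends only on the future. The point of the $i$-th section above $(x,a)$ has height $-\int\vartheta_i$, the integral being taken along the path
$$(0,0)\to(x,0)\to(x,a).$$
Now let $w$ end with $i$. Following the itinerary $w$, the flow carries the central unstable leaf of the first rectangle of $w$ to a strong unstable leaf above a line $a=a_w$, with $a_w\in a([w]^-)$. For a suitable constant time $t_w$, the point of this leaf above $(x,a_w)$ has height $-\int\vartheta_i$ along the path
$$(0,0)\to(0,a_w)\to(x,a_w).$$
The difference of the two heights is $\tau_w-t_w$. By Stokes' theorem it equals $\pm\int_0^{a_w}\!\int_0^x\omega_i$, with a sign depending only on $i$. This is (B). \hfill\qed

\end{document}
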